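\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Defocusing NLS blow-up without computer assistance]{Blow-up for energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five, without computer assistance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Buck, Carballeira, G\'omez-Serrano and Shi proved with computer assistance that the equation $i\partial_tu+\Delta u-|u|^{p-1}u=0$ in $\mathbb R^d$ has asymptotically self-similar blow-up solutions with smooth, radial, compactly supported data when $(d,p)\in\{(3,27),(4,9),(5,7)\}$. We prove the same theorem by hand. The profile comes from a winding number argument at large frequency, whose only numerical input is the sign of two explicit quadratic polynomials for each pair. The argument yields infinitely many profiles.
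\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the defocusing equation
\begin{equation}\label{eq:nls}
i\partial_tu+\Delta u-|u|^{p-1}u=0,\qquad (t,x)\in[0,T)\times\mathbb R^d .
\end{equation}
Its critical Sobolev exponent is $s_c=\frac d2-\frac2{p-1}$, and it is called energy supercritical when $s_c>1$. We give a new proof of the following theorem of Buck, Carballeira, G\'omez-Serrano and Shi \cite[Theorem~1.1]{BCGS}.

\begin{thm}\label{thm:main}
Let $(d,p)\in\{(3,27),(4,9),(5,7)\}$. Equation \eqref{eq:nls} has a solution $u$ with radial data in $C_c^\infty(\mathbb R^d;\mathbb C)$ which lies in $C([0,T);H^m)$ for all integers $m\ge0$ and blows up at a finite time $T>0$. For some $\Omega\in\mathbb R$, some $\mu>0$ and a smooth radial self-similar profile $Q\not\equiv0$, it satisfies, as $t\uparrow T$,
\[
\Big\|(T-t)^{\frac1{p-1}}e^{i\Omega\tau}u\big(t,\sqrt{T-t}\,\cdot\big)-Q\Big\|_{L^\infty}=O((T-t)^\mu),\qquad \tau=\log\frac T{T-t},
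\]
as well as
\[
\|u(t)\|_{L^\infty}=\frac{\|Q\|_{L^\infty}+O((T-t)^\mu)}{(T-t)^{\frac1{p-1}}},\qquad \|u(t)\|_{\dot H^{s_c}}\to\infty .
\]
\end{thm}

\begin{rem}
In \cite{BCGS} the profile is found numerically and then validated with $896$-bit interval arithmetic, in a parameter box of radius at most $2^{-220}$. The proof below needs no numerical solution, no validated integration and no special functions, and it uses no result of \cite{BCGS}. It produces profiles with arbitrarily large $|\Omega|$. It does not locate them, and it says nothing about the particular profiles computed in \cite{BCGS}.
\end{rem}

\begin{rem}
The values of $d$ and $p$ matter in two places: the position of the roots \eqref{eq:roots}, and the table in Lemma~\ref{lem:barriers}. No other constant has to be evaluated.
\end{rem}

\subsection{Historical background}

Defocusing solutions are global at the energy critical exponent; see \cite{CKSTT} for $d=3$. Above it, scattering is known in many cases if the critical norm is assumed to stay bounded \cite{KV}. Bourgain \cite{Bourgain} raised the question of global regularity in this range. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} answered it negatively for several pairs with $d\ge5$, using smooth imploding solutions of the compressible Euler equations \cite{MRRS1}; a non-radial version is in \cite{CGSS}. Those solutions do not follow the scaling of \eqref{eq:nls}.

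Blow-up at the scaling rate was obtained in \cite{BCGS}, by validated shooting in the style of Dahne and Figueras \cite{DF}. This is the only earlier proof of Theorem~\ref{thm:main} that we know. A preprint of OpenAI \cite{OpenAI} constructs stable self-similar blow-up on $\mathbb T^{12}$ for large $p$, from the limit $p\to\infty$ and a degree computed with exact arithmetic certificates. For recent results on the defocusing wave equation see \cite{CIP,SWZ}.

From \cite{BCGS} we keep the ansatz, the requirement of a non-oscillating tail, the mass flux identity, the space of perturbations, the finite-dimensional correction of the data and the argument for the critical norm. Their stability scheme builds in turn on \cite{MRRS,Li}. The profile construction below is different, but its tools are known. The Euler phase portrait is that of \cite{MRRS1}, and the trajectory that matters to us is the collapsing cavity of Hunter and Lazarus \cite{Hunter,Lazarus,JT}. Explicit barriers in this portrait are used in \cite{BCG}. In the language of \cite{Benoit,SW}, the relevant sonic point is a folded saddle and our reference solution is its faux canard. We rescale near it as in \cite{KS}, and use the standard iteration for approximate slow manifolds \cite{MacKay}. Our relative energy is a nonlinear analogue of the monotone quadratic forms of third order oscillation theory \cite{Hanan}. Lemma~\ref{lem:test} is an instance of the test function method \cite{MP}. The idea of bounding a topological quantity by polynomial approximation and B\'ezout's theorem is taken from Yomdin \cite{Yomdin}.

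\subsection{Strategy of the proof}

The solutions of the profile equation with a non-oscillating tail form a family with two parameters. We follow them inward and must show that one of them stays bounded up to the origin.

We take $\Omega$ large and negative. The equation is then a fast oscillator with slowly varying coefficients, and its equilibria move according to the self-similar Euler equations. We select the solutions that pass close to a sonic point, and count their oscillations between that point and the origin. The Euler solution issued from a cavity breaks down before it reaches this sonic point (Lemma~\ref{lem:barriers}). This forces some members of the family to oscillate many times.

Suppose that no member is regular at the origin. We then find a simple arc in the parameter strip, running to $\Omega=-\infty$, along which oscillations can be gained only near the sonic point and their number is at least $|\Omega|^{1/2}$. The phase of the oscillation near the sonic point must therefore turn about that many times along the arc. On the other hand, for any $\epsilon>0$ this phase is well approximated using polynomials of degree $|\Omega|^\epsilon$ in the parameters. By B\'ezout's theorem it turns only $O(|\Omega|^{2\epsilon})$ times, a contradiction.

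To reach compactly supported data, we view $Q$ as a fixed point of the map that solves \eqref{eq:nls} for a fixed time and rescales. The derivative of this map has essential spectral radius less than one, and one application of the implicit function theorem finishes the proof.

\section{Self-similar profile equation}\label{sec:equation}

Put $a=\frac2{p-1}$, $\ell=2a$, $n=\frac d2$ and $s=s_c=n-a$. The function
\[
(T-t)^{-a/2}e^{-i\Omega\tau}Q\big(x/\sqrt{T-t}\big)
\]
solves \eqref{eq:nls} exactly when
\begin{equation}\label{eq:Q}
\Delta Q-|Q|^{p-1}Q+\Omega Q+\tfrac i2\,(aQ+y\cdot\nabla Q)=0 .
\end{equation}
For radial $Q$ and $\Omega<0$, set $\xi=|y|^2/8$, $b=-2\Omega$ and $Q=2^{-a/2}e^{-i\xi}P(\xi)$. Then
\begin{equation}\label{eq:P}
\xi P''+nP'+(\xi-b-is)P=|P|^{2/a}P .
\end{equation}
Solutions are taken modulo a constant phase, on their maximal interval. Where $P\neq0$ we use the real variables
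\[
\varepsilon=\frac1\xi,\qquad z=\frac b\xi,\qquad h=\frac{|P|^{2/a}}\xi,\qquad \frac{P'}P=\varepsilon v+iw,\qquad f=w^2+h+z-1 .
\]
With $D=\xi\,d/d\xi$, equation \eqref{eq:P} becomes
\begin{equation}\label{eq:system}
Dw=s-(n+2v)w,\qquad Dh=\Big(\frac{2v}a-1\Big)h,\qquad \varepsilon^2\big(Dv+v^2+(n-1)v\big)=f .
\end{equation}
Equivalently, the modulus and the flux $m=\xi^n\operatorname{Im}(\overline PP')$ satisfy
\begin{equation}\label{eq:flux}
m'=s\xi^{n-1}|P|^2,\qquad (\xi^n|P|')'=\xi^nf|P| .
\end{equation}
Define
\[
q(w)=1-2sw+(d-1)w^2,\qquad \Lambda=4w|w|-\frac{2h}a .
\]
Applying $D+1$ to the last equation of \eqref{eq:system} gives, for $w\ge0$,
\begin{equation}\label{eq:v}
\varepsilon^2\big(D^2v+(n-2+2v)Dv-(n-1+v)v\big)+\Lambda v=-q(w).
\end{equation}
Thus $v$ is a fast oscillator where $\Lambda>0$. We call such states \emph{supersonic}.

We say that $P$ is \emph{trapped} at $\xi$ if $(|P|^2)'<0$ and $h+z>1$ there. Trapping is the only obstruction to regularity at the origin.

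\begin{lem}\label{lem:trap}
A solution trapped at $\xi$ is trapped at all smaller points of its interval. A solution trapped nowhere in $[\xi_1,\xi_2]$ satisfies $|P|^{2/a}\le\max\{\xi_2,|P(\xi_2)|^{2/a}\}$ there. A solution that is never trapped extends to $\xi=0$, and $Q$ is then smooth at the origin.
\end{lem}

\begin{proof}
At trapped points $f>0$. As $\xi$ decreases, $\xi^n|P|'$ therefore decreases by \eqref{eq:flux}, and $h+z$ increases. This proves the first claim. If the bound failed, $|P|^{2/a}$ would have negative derivative at a point where it exceeds $\xi_2$, and that point would be trapped.

A solution that is never trapped is thus bounded to the left of any point, so it exists down to $0$ and $(\xi^nP')'=O(\xi^{n-1})$. The limit of $\xi^nP'$ at $0$ vanishes, because $n>1$ and $P$ is bounded. Hence $P'$ is bounded, and $Q$ is a Lipschitz weak solution of \eqref{eq:Q} near the origin. Since $p$ is odd, elliptic regularity makes it smooth.
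\end{proof}

\subsection{The Euler limit}

For the three pairs, in order, the roots $w_-<w_+$ of $q$ are
\begin{equation}\label{eq:roots}
\tfrac{37\mp\sqrt{17}}{52}\ \ (0.6322\ldots,\ 0.7908\ldots);\qquad \tfrac12,\ \tfrac23;\qquad \tfrac13,\ \tfrac34 .
\end{equation}
In each case the numbers $z_\pm=1-(1+\ell)w_\pm^2$ satisfy $0<z_+<z_-<1$. Until Section~\ref{sec:blowup}, the letter $t$ denotes
\[
t=\log(z_+/z),\qquad\text{so that } D=d/dt .
\]
Let $t_v<t_-<0$ correspond to $z=1$ and $z=z_-$. The \emph{sonic point} is the state $t=0$, $w=w_+$, $\Lambda=0$.

For $w\ge0$ put $J=wh^a=m\xi^{-n-a}$. For fixed $t$ and $J>0$, the function $f=J^2h^{-2a}+h+z-1$ is strictly convex in $h$, and its derivative has the sign of $-\Lambda$. Its minimum is $-\delta$, where
\[
\delta=1-z-(1+\ell)\omega^2,\qquad \omega(\ell\omega^2)^a=J ,
\]
and it is attained when $w=\omega$. If $\delta\ge0$, let $H(t,J)$ be the larger root of $f$. For $J=0$ set $\omega=0$ and $H=1-z$. From \eqref{eq:system},
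\begin{equation}\label{eq:delta}
DJ=sh^a-(n+a)J,\qquad (D+1)\delta=q(\omega)+2s\omega\Big(1-\frac\omega w\Big).
\end{equation}
At a point where $\delta=0$, we have $q(\omega)<0$ exactly when $t_-<t<0$.

An \emph{Euler solution} is a solution of \eqref{eq:system} with the last equation replaced by $f=0$. It satisfies $\Lambda v=-q(w)$. On the branch $h=H$ it solves
\[
DJ=\Phi(t,J):=sH(t,J)^a-(n+a)J .
\]
Since $\Phi$ decreases in $J$, a subsolution that starts below a supersolution stays below it. The next lemma says that the solution starting from $J(t_v)=0$ reaches $\delta=0$ strictly between $t_-$ and $0$.

\begin{lem}\label{lem:barriers}
The equation $DJ=\Phi$ has a supersolution $J^+$ on $[t_v,t_-]$, and a subsolution $J^-$ on $[t_v,t_c]$ for some $t_c\in(t_-,0)$, with $J^\pm(t_v)=0$. Along $J^+$ we have $\delta>0$ on $(t_v,t_-]$. Along $J^-$ we have $\delta(t_c)=0$.
\end{lem}

\begin{proof}
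Let $\alpha=\frac{2+\ell}{2s}$ and consider the curves
\[
h=w(\alpha-kw),\qquad z=1-w^2-h,\qquad 0\le w\le w_k:=\frac\alpha{k+\ell}.
\]
On them $h=H$, and $\delta$ vanishes only at the two ends. For the values of $k$ below, $-dz/dw=\alpha+2(1-k)w>0$, so $J=wh^a$ is a function of $t$. Expanding gives
\[
2\big(\alpha+2(1-k)w\big)h^{1-a}(DJ-\Phi)=w^2(c_0+c_1w+c_2w^2),
\]
where
\begin{gather*}
c_0=(d-2)\alpha^2-2(2+\ell)+(4+\ell)k,\qquad c_2=-2(d-1)k(1-k),\\
c_1=\alpha\big(2d+\ell-2-(3d-4)k\big)+4sk(1-k).
\end{gather*}
We have $\alpha=\frac{28}{37},\frac57,\frac8{13}$ for the three pairs. The following rational numbers are rounded to the digits shown.
\[
\begin{array}{c|c|c|r|r|r|c}
 &(d,p)&k&c_0&c_1&c_2&w_k\\ \hline
 &(3,27)&1&0.41883&-0.64033&0&0.656\\
J^+&(4,9)&0.9&0.07041&0.13&-0.54&0.510\\
 &(5,7)&1.1&0.93609&-3.06615&0.88&0.348\\ \hline
 &(3,27)&0.81&-0.37040&0.95463&-0.6156&0.785\\
J^-&(4,9)&0.8&-0.37959&1.19143&-0.96&0.549\\
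 &(5,7)&0.8&-0.46391&1.30462&-1.28&0.420
\end{array}
\]
In the first three rows the quadratic is concave or decreasing on $[0,w_-]$. It is positive at $0$, and its values at $w_-$ exceed $0.013$, $0.0004$ and $0.011$. Since $w_-<w_k$, we have $z<z_-$ at $w=w_-$, so this part of the curve covers $[t_v,t_-]$. In the last three rows $c_1^2<4c_0c_2$, the closest case being $0.9113<0.9120$, so the quadratic is negative. There $w_-<w_k<w_+$, which means $t_-<t_c<0$.
\end{proof}

We turn to the supersonic branch. Where $\Lambda>0$, put $\beta=-q(w)/\Lambda$ and let a dot denote $\Lambda D=d/d\sigma$. By \eqref{eq:system},
\begin{equation}\label{eq:slow}
\begin{gathered}
\dot w=\Lambda\big(s-(n+2v)w\big),\qquad \dot\Lambda=\Lambda B,\qquad \dot\beta=-q'(w)\big(s-(n+2v)w\big)-\beta B,\\
B=8w\big(s-(n+2v)w\big)-(4w^2-\Lambda)(2v/a-1).
\end{gathered}
\end{equation}
Euler solutions correspond to $v=\beta$. We also record the identity
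\begin{equation}\label{eq:zt}
z_+-z=(1+\ell)(w^2-w_+^2)-\tfrac a2\Lambda-f .
\end{equation}

\begin{lem}\label{lem:euler}
\begin{enumerate}[(i)]
\item A supersonic Euler solution continues forward until $\delta=0$, and this can happen only at a time in $(t_-,0]$. If it never happens, then $(w,h)\to(1,0)$.
\item At the sonic point and with $v=\beta$, the equation for $\beta$ reads $\dot\beta=\Pi(\beta)$, where $\Pi$ is a convex quadratic with roots $\beta_-<0<\beta_+$. For each root, a smooth Euler solution passes through the sonic point with $v=\beta_\pm$ and $\mp D\Lambda>0$ there.
\item The solution with $v=\beta_+$ is the only supersonic one that arrives at $\delta=0$ at $t=0$. It is supersonic on an interval $(t_f,0)$, with $t_v<t_f\le t_-$ and $\delta(t_f)=0$.
\end{enumerate}
\end{lem}

We call the solution in (iii) the \emph{reference solution}.

\begin{proof}
(i) On a supersonic solution $\omega^2<(1-z)/(1+\ell)<w^2$. For $t\le t_-$ this gives $\omega<w_-$, hence $(D+1)\delta>0$. If $\delta\to0$ at a positive time, then $D\delta\to q(\omega)>0$, which is absurd. Next, $w_\infty=(1+\ell)^{-1/2}$ exceeds $w_+$, so $0<q(w_\infty)=2w_\infty((n+a)w_\infty-s)$. Thus $D\log J=s/w-n-a\le-c$ for large $t$, unless $J\equiv0$. Hence $h\to0$ and $w\to1$.

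(ii) At the sonic point $2w_+(s-nw_+)=1-w_+^2$, and $B=4-B_1v$ with $B_1=16w_+^2(1+\ell)/\ell$. The leading coefficient of $\Pi$ is $B_1$, and
\[
\Pi(0)=-q'(w_+)\frac{1-w_+^2}{2w_+}<0,\qquad \Pi(4/B_1)=-\frac{q'(w_+)z_+}{2(1+\ell)w_+}<0 .
\]
So $\beta_-<0<4/B_1<\beta_+$. Solving $q(w)=-\beta\Lambda$ for $w$ near $w_+$, we get a planar system in $(\Lambda,\beta)$ with hyperbolic saddles at $(0,\beta_\pm)$. Their invariant curves transverse to $\Lambda=0$ are the two solutions.

(iii) The smaller root of $f$ increases with $J$. By \eqref{eq:delta}, two supersonic solutions therefore cannot merge forward in time. Going backward, $D\log J\le C(t-t_v)^{-1/2}$ keeps $J$ away from $0$. So $\delta$ vanishes at some $t_f>t_v$, and there $q(\omega)\ge0$.
\end{proof}

\subsection{A relative energy}

Let $(w_0,h_0,v_0)$ be a smooth Euler solution with $w_0,h_0>0$, and let $\Lambda_0$ be its value of $\Lambda$. We compare $P$ with it through
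\[
\phi=(h/h_0)^{a/2},\qquad \chi=\phi^2w/w_0,\qquad \mathcal F=\varepsilon^2(D\phi)^2+(\phi-1)^2+(\chi-1)^2 .
\]
Put $\gamma=s/w_0$, $g=h_0/w_0^2$ and $k_0=Dv_0+v_0^2+(n-1)v_0$. Then $D\phi=(v-v_0)\phi$ and
\begin{equation}\label{eq:rel}
\begin{gathered}
\varepsilon^2\big(D^2\phi+(2v_0+n-1)D\phi+k_0\phi\big)=\phi f,\qquad D\chi=\gamma(\phi^2-\chi),\\
f=\mathsf f(\phi^2),\qquad \mathsf f(r):=w_0^2(\chi^2r^{-2}-1)+h_0(r^{1/a}-1).
\end{gathered}
\end{equation}
With $\Psi=\int_1^{\phi^2}(r^{1/a}-1)\,dr\ge0$, define
\[
G=\frac1{w_0^2}\Big(\varepsilon^2(D\phi)^2+\int_{\phi^2}^1\mathsf f\Big)=\frac{\varepsilon^2}{w_0^2}(D\phi)^2+(\phi^2-1)\Big(1-\frac{\chi^2}{\phi^2}\Big)-g\Psi,\qquad \Gamma=b^2G .
\]
Using \eqref{eq:rel} and $D\log(\varepsilon/w_0)=2v_0+n-1-\gamma$, we find
\[
DG=-\frac{2\varepsilon^2}{w_0^2}\big(\gamma(D\phi)^2+k_0\phi D\phi\big)-2\gamma\chi(1-\phi^{-2})(\phi^2-\chi)-(Dg)\Psi .
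\]
With $\tilde\gamma=2\gamma\chi/(1+\chi)$, this rearranges to
\begin{equation}\label{eq:G}
DG+\tilde\gamma G=-\frac{2\gamma}{1+\chi}\Big(\frac{\varepsilon^2}{w_0^2}(D\phi)^2+\chi^2(\phi-\phi^{-1})^2\Big)-(Dg+\tilde\gamma g)\Psi-\frac{2\varepsilon^2}{w_0^2}k_0\phi D\phi .
\end{equation}
For $\phi$ and $\chi$ near $1$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\begin{gathered}
w_0^2G=\varepsilon^2(D\phi)^2+\Lambda_0(\phi-1)^2+O\big(|\phi-1|^3+|\phi-1||\chi-1|\big),\\
|\chi-1|\le C\big(|f|+\Lambda_0^2+(\phi-1)^2\big).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:energy}
\begin{enumerate}[(i)]
\item Consider solutions $P_k$ with $b_k\to\infty$, and Euler solutions with $\Lambda_0\ge c>0$ on a fixed compact interval. If $\mathcal F\to0$ along some sequence of points of the interval, then $P_k$ eventually exists without zeros on all of it, and $\mathcal F\to0$ uniformly.
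\end{enumerate}
For the reference solution there is a small $\theta>0$ such that the following hold whenever $|t|\le2\theta$, $|\phi-1|+|\chi-1|\le2\theta$ and $b$ is large.
\begin{enumerate}[(i),start=2]
\item $DG+\tilde\gamma G\le-c(\phi-1)^2+Cb^{-2}$. In particular $D\Gamma<0$ when $\Gamma$ exceeds a fixed constant.
\item If $t\le0$ and $\Lambda\ge0$, then
\[
\Gamma\le C\big(1+v^2+b^2|\phi-1||f|\big),\qquad (\phi^2-1)(\chi-1)\ge-C|\phi-1||f| .
\]
\item If $t\le0$, $|v|\le b^{-2}$ and $|\min\{\Lambda,Dv\}|\le b^{-2}$, then $\Gamma\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For large $K$ and small $\mathcal F$, the quantity $G+K(\chi-1)^2$ is comparable to $\mathcal F$. Its derivative is $O(\mathcal F+\varepsilon^2)$, and Gronwall's inequality applies.

(ii) Since $g=\frac a2(4-\Lambda_0/w_0^2)$, we have $Dg>0$ near $t=0$. Use Young's inequality on the last term of \eqref{eq:G}.

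(iii) Let $r=\phi^2$. The function $\mathsf f$ is strictly convex, and
\[
\mathsf f'(r)=-\Lambda/(2r)\le0,\qquad \mathsf f'(1)=-\Lambda_0/2-2\mathsf f(1)\le-2\mathsf f(1).
\]
If $r\ge1$ or $\mathsf f(1)\ge0$, then $\mathsf f$ decreases between $r$ and $1$. Otherwise $\mathsf f\le\max\{f,0\}$ on $[r,1]$. In all cases $(1-r)\mathsf f(r')\le|1-r||f|$ for $r'$ between $r$ and $1$. Averaging over $r'$ gives the first inequality, and $r'=1$ gives the second.

(iv) By \eqref{eq:system}, $f\ge-Cb^{-2}$. If $\Lambda>b^{-2}$, then $|f|\le Cb^{-2}$ and (iii) applies. Otherwise $r$ is within $Cb^{-2}$ of the minimum point $r_*$ of $\mathsf f$, so $\mathsf f\ge-Cb^{-2}$ everywhere. If $r_*\ge1$, this gives $\int_{r_*}^1\mathsf f\le Cb^{-2}$. If $r_*<1$, then $\mathsf f'(1)>0$, so $\mathsf f(1)<0$ and the integral is negative.
\end{proof}

From now on $\theta$ is fixed, and $\phi,\chi,\mathcal F,G,\Gamma$ refer to the reference solution.

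\section{Construction of the self-similar profile}\label{sec:profile}

\begin{thm}\label{thm:profile}
There are arbitrarily large negative $\Omega$ for which \eqref{eq:Q} has a smooth radial solution on $\mathbb R^d$ such that, for large $|y|$,
\begin{equation}\label{eq:symbol}
|Q(y)|\ge c|y|^{-a},\qquad |\nabla^jQ(y)|\le C_j|y|^{-a-j}\quad(j\ge0).
\end{equation}
\end{thm}

The proof uses the following constants, chosen in this order: $A$ large, $\eta\in(0,\theta)$ small, $L$ large, $\nu\in(0,1)$ small, an integer $N$ with $\nu N$ large, and $\lambda_0$ small. Each statement is meant for such a choice. Constants $c,C$ without subscripts never depend on $\nu$, $N$ or $\lambda_0$, except in statements about a single fixed profile.

\subsection{Exterior solutions at infinity}

Put $E=\varepsilon^2/\Lambda^3$ and $X=(w,\Lambda,\beta,E)$. Together with $\dot E=-(2\Lambda+3B)E$, the system \eqref{eq:slow} takes the form $\dot X=F(X,v)$ with $F$ polynomial. Equation \eqref{eq:v} becomes
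\begin{equation}\label{eq:fast}
v=\beta-E\big(\ddot v+F_1(X,v)\dot v+F_0(X,v)\big)
\end{equation}
with polynomials $F_0,F_1$. We first isolate the oscillating part of $v$.

\begin{lem}\label{lem:normal}
There are polynomials $V_K(X)$, $K\ge0$, with $V_0=\beta$ and $V_{K+1}-V_K$ divisible by $E^{K+1}$, such that $y_K=v-V_K(X)$ and $Y_K=y_K+i\sqrt E\,\dot y_K$ satisfy
\begin{equation}\label{eq:normal}
\dot X=F(X,V_K+\operatorname{Re}Y_K),\qquad \dot Y_K=-iE^{-1/2}Y_K+R_K(X,Y_K).
\end{equation}
If $|w|,|\Lambda|,|\beta|,|y_K|\le M$ and $E$ is small in terms of $M$ and $K$, then
\begin{equation}\label{eq:gronwall}
\Big|\frac d{d\sigma}|Y_K|\Big|\le|R_K|\le C_M|Y_K|+E^K,
\end{equation}
with $C_M$ independent of $K$. If also $|Y_K|\le M$, and $\log E$ is used as a coordinate in place of $E$, then $F$ and $R_K$ are $C_M$-Lipschitz.
\end{lem}

\begin{proof}
Let $\partial_K=F(X,V_K)\cdot\nabla_X$ and
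\[
V_{K+1}=\beta-E\big(\partial_K^2V_K+F_1(X,V_K)\partial_KV_K+F_0(X,V_K)\big).
\]
Each $\partial_K$ preserves divisibility by powers of $E$, so the claim on $V_{K+1}-V_K$ follows by induction. Along a solution, $\dot V_K-\partial_KV_K$ is a polynomial multiple of $y_K$. Hence \eqref{eq:fast} gives
\[
E\ddot y_K+y_K=V_{K+1}-V_K+E(\pi_0y_K+\pi_1\dot y_K)
\]
with polynomials $\pi_0,\pi_1$ in $(X,y_K)$. This is \eqref{eq:normal} with
\[
-iR_K=\Big(\frac{\dot E}{2E}+\pi_1\Big)\operatorname{Im}Y_K+\sqrt E\,\pi_0\operatorname{Re}Y_K+\frac{V_{K+1}-V_K}{\sqrt E}.
\]
Modulo $E$, the polynomials $V_K,\pi_0,\pi_1$ do not depend on $K$. The bounds follow.
\end{proof}

Conversely, take a solution of \eqref{eq:normal} on the invariant set $q(w)+\beta\Lambda=0$, with $w>0$ and $0<\Lambda<4w^2$. It determines $h$, $\varepsilon$, $v$, and then $z$ by the last equation of \eqref{eq:system}. Equation \eqref{eq:v} says that $Dz=-z$. So we obtain a solution of \eqref{eq:P} with $b=z/\varepsilon$.

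Near the sonic point, if $\beta$ is bounded and $|f|\le\Lambda^2$, then \eqref{eq:zt} gives
\begin{equation}\label{eq:tLambda}
t=\Lambda\,\Sigma(\beta)+O(\Lambda^2)
\end{equation}
with $\Sigma$ affine and decreasing. By Lemma~\ref{lem:euler}(ii), $\Sigma(\beta_-)>0$. Fix $\kappa_1\in(\beta_-,0)$ with $\Sigma(\kappa_1)>0$. Our parameter strip is
\[
\mathcal P=\{\vartheta=(\kappa,\lambda):\ -A\le\kappa\le\kappa_1,\ 0<\lambda\le\lambda_0\}.
\]
Let $X_\vartheta=(w,\lambda,\kappa,\lambda^\nu)$, where $w$ is the solution of $q(w)=-\kappa\lambda$ near $w_+$.

\begin{prop}\label{prop:exterior}
There is a family of solutions of \eqref{eq:P}, continuous in $\vartheta\in\mathcal P$, such that at some time $t_g=t_g(\vartheta)$
\begin{equation}\label{eq:gate}
|X-X_\vartheta|+|Y_N|\le C_N\lambda^{\nu N},\qquad t_g\asymp\lambda,\qquad b^{-2}\asymp\lambda^{3+\nu}.
\end{equation}
Each solution exists for $t\ge t_g$ with $0<h\le C$, and the corresponding $Q$ satisfies \eqref{eq:symbol}.
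\end{prop}

\begin{proof}
Let $\bar X(\sigma)$, $\sigma\ge0$, solve $\dot{\bar X}=F(\bar X,V_N(\bar X))$ with $\bar X(0)=X_\vartheta$. While $\Lambda$ is below a small constant $\Lambda_1$, we have $\dot\beta=\Pi(\beta)+O(\Lambda)+O_N(E)$. Since $\Pi(-A)>0>\Pi(\kappa_1)$, the component $\beta$ stays in $[-A,\kappa_1]$, and so $B\ge3$. Thus $E$ decays exponentially and $\Lambda$ grows to $\Lambda_1$.

By \eqref{eq:tLambda}, the state is then within $\lambda^\nu$ of a compact set of supersonic Euler states with $t>0$. By Lemma~\ref{lem:euler}(i) these flow to $(1,4,-a/2,0)$. On $q+\beta\Lambda=0$ this point is a sink, with eigenvalues $-4,-8,-8$ in the coordinates $(1-w^2-h,h,E)$. Hence $\bar X$ converges to it exponentially, with $|\bar X|\le C$ and $\bar E\le C\lambda^\nu e^{-c\sigma}$.

Solve \eqref{eq:normal} with $K=N$ backward from $(\bar X(\sigma_1),0)$. Using the coordinate $\log E$, Lemma~\ref{lem:normal} and Gronwall's inequality give, for $cN>2C$ and $0\le\sigma\le\sigma_1$,
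\begin{equation}\label{eq:close}
|X-\bar X|+|Y_N|\le C_N\int_\sigma^\infty e^{C(\sigma'-\sigma)}\bar E^N\,d\sigma'\le C_N\lambda^{\nu N}e^{-cN\sigma}.
\end{equation}
A subsequential limit as $\sigma_1\to\infty$ obeys \eqref{eq:close} for all $\sigma\ge0$. For any solution obeying \eqref{eq:close}, $E^{-1/2}Y_N\to0$. So the norm $\Delta$ of the difference of two such solutions eventually satisfies $|\dot\Delta|\le C\Delta$. Since $\Delta=O(e^{-cN\sigma})$, it vanishes. Uniqueness and the uniform bound imply continuity in $\vartheta$. Let $t_g$ correspond to $\sigma=0$. Then \eqref{eq:gate} follows from \eqref{eq:close} and \eqref{eq:tLambda}. The equations preserve the positivity of $w$, $h$ and $\Lambda$.

Now fix $\vartheta$. For $K>N$ we have $Y_K=O(e^{-cN\sigma})$, and integrating \eqref{eq:gronwall} from infinity improves this to $O(e^{-cK\sigma})$. Each differentiation of \eqref{eq:normal} costs at most a factor $E^{-1/2}=O(e^{C\sigma})$. As $K$ is arbitrary, all $D^jv$ and $D^jw$ are bounded for $t\ge t_g$. Also $D\log|P|=v\to-a/2$ exponentially, so $|Q|\asymp|y|^{-a}$. Finally
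\[
D\log Q=v+i\xi(w-1)=v+i\,\frac{\xi f-|P|^{2/a}-b}{1+w}
\]
is bounded together with all its $D$-derivatives. This gives \eqref{eq:symbol}.
\end{proof}

By Lemma~\ref{lem:trap}, it remains to show that some member of this family is never trapped.

\subsection{Passage through the sonic point}

Let $\mathcal S\subset\mathcal P$ be the relatively open set of parameters for which $P$ exists on $[-\eta,t_g]$ and satisfies $|\phi-1|+|\chi-1|<\theta$ there. For $\vartheta\in\mathcal S$, Lemma~\ref{lem:energy}(ii) shows that $D\Gamma<0$ wherever $\Gamma\ge L$. Hence
\[
I=[0,t_g]\cup\{t\in[-\eta,0]:\Gamma(t)\le5L\}
\]
is an interval. Our aim is to bound $v$ on $I$.

\begin{lem}\label{lem:test}
Let $\vartheta\in\mathcal S$ and $0<t_1\le t_g$. Suppose that $\rho=\Lambda(t_1)\in(0,\sqrt\lambda)$, and that $E(1+|v|)\le1$ and $|f|\le\rho^2$ at $t_1$. Then $t_1\le C\rho$ and $\int_0^{t_1}\Lambda^2\,dt\le C\rho^3$, with $C$ independent of $A$ and $\eta$.
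\end{lem}

\begin{proof}
Fix $K\ge1$ and work on $[t_1-K\rho,t_1]$. Near the sonic point, $|1-\omega/w|\asymp|\Lambda|$ and $f+\delta\asymp\Lambda^2$. Moreover $q(\omega)=q_1(t)+O(\delta)$, with $q_1(0)=0<q_1'(0)$. Integrating \eqref{eq:delta} backward from $t_1$ gives
\begin{equation}\label{eq:flower}
f(t)\ge c\Lambda^2+c\,t_1(t_1-t)-C_K\rho^2-C\int_t^{t_1}|\Lambda| .
\end{equation}
The function $R=b^{-a/2}|P|\asymp1$ solves $D(z^{1-n}DR)=b^2z^{-1-n}Rf$. Since $\omega$ is Lipschitz, $|R-R(t_1)|\le C_K(|\Lambda|+\rho)$. Multiply the equation by $\zeta=(K-(t_1-t)/\rho)^4$ and integrate by parts twice against $R-R(t_1)$. Using \eqref{eq:flower} and $b^{-2}(1+|v(t_1)|)\le C\rho^3$, we get
\[
\int\zeta\Lambda^2+t_1\rho^2\le C_K\rho^3+C_K\rho\int\zeta^{1/2}|\Lambda| .
\]
The last term is absorbed by Young's inequality. The choice $K=1$ gives $t_1\le C\rho$, and then $K=C+1$ gives the second claim.
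\end{proof}

\begin{prop}\label{prop:sonic}
\begin{enumerate}[(i)]
\item The set $\mathcal S$ does not meet the side $\kappa=-A$. It contains the side $\kappa=\kappa_1$, on which $\Gamma(-\eta)\le L$.
\item For $\vartheta\in\mathcal S$ we have, on $I$,
\[
|v|\le C,\qquad \Lambda\ge c|t|-Cb^{-2/3},\qquad |\phi-1|+|\chi-1|\le C\lambda .
\]
\item At points of $I$ with $t\le-\lambda/2$ we have $|\beta|\le A$. If also $\Gamma\ge L$, then $|\phi-1|\le Cb^{-1}|t|^{-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use Lemma~\ref{lem:normal} as long as it is effective, and the relative energy afterwards.

\emph{Step 1: estimates while the oscillation is small.}
Let $K\le N$, and let $E_*$ be small in terms of $A$ and $K$. Suppose that on $[t_1,t_g]$ the solution is near the sonic point and
\begin{equation}\label{eq:boot}
|\beta|\le A+1,\qquad 0<E\le E_*,\qquad |Y_K|\le\sqrt E .
\end{equation}
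Then $|v|+|\dot v|\le C$, and so $|f|\le Cb^{-2}/\Lambda\le\Lambda^2$. By \eqref{eq:zt}, \eqref{eq:taylor} and Lemma~\ref{lem:energy}(iii),
\begin{equation}\label{eq:step1}
|t|+|\phi-1|\le C\Lambda,\qquad |\chi-1|\le C\Lambda^2,\qquad \Gamma\le C<L\ \text{ for }t\le0 .
\end{equation}
Let $\rho=\min_{[t_1,t_g]}\Lambda$ and $E_1=b^{-2}\rho^{-3}\le CE_*$. Since $|D\Lambda|\le C$ and $|t|\le C\Lambda$,
\[
\Lambda\asymp|t|+\rho,\qquad E\asymp E_1(1+|t|/\rho)^{-3}.
\]
Integrate \eqref{eq:gronwall} backward from $t_g$, with $d\sigma=dt/\Lambda$. For large $K$ this gives
\begin{equation}\label{eq:Ybound}
|Y_K|\le C_KE^K\quad(t\ge0),\qquad |Y_K|\le C_KE_1^K(1+|t|/\rho)^C\quad(t\le0).
\end{equation}

\emph{Step 2: the side $\kappa=\kappa_1$.}
Take $K=N$. While \eqref{eq:boot} holds and $t\ge-\eta$, we have $\Lambda\le C\eta$, and $\dot\beta$ is close to $\Pi(\beta)$. Going backward, $\beta$ therefore enters a small neighborhood of $\beta_+$ within a bounded $\sigma$-time and stays there. In that neighborhood $B<0$. Hence $\rho\ge c\lambda$ and $E\le C\lambda^\nu$, and \eqref{eq:Ybound} gives $|Y_N|\le\lambda^{\nu N-C}\ll\sqrt E$. So \eqref{eq:boot} persists down to $-\eta$, and \eqref{eq:step1} proves the second half of (i).

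\emph{Step 3: a general $\vartheta\in\mathcal S$.}
Fix a large $K$ depending only on $A$. Decrease $t_1$ for as long as \eqref{eq:boot} holds and $-t_1\le\min\{\eta,b^2\rho^4\}$. For $t\le0$ we then have $|t|/\rho\le1/E_1$. So \eqref{eq:Ybound} gives $|Y_K|\le\frac12\sqrt E$ on $[t_1,t_g]$ if $E_*$ is small. The value $\beta=A$ is not reached, because $\dot\beta>0$ there. A point with $\beta\le1-A$ would have $t\ge cA\Lambda$ by \eqref{eq:zt}, which contradicts Lemma~\ref{lem:test} for large $A$. This also proves the first half of (i).

If $t_1<0$, then $D(\chi-1)^2\ge-Cb^{-2}-C(\chi-1)^2$ on $[t_1,0]$, by \eqref{eq:rel} and Lemma~\ref{lem:energy}(iii). Hence $(\chi-1)^2\le C(\rho^4+b^{-2}|t|)\le C\rho^4$. Thus $\mathsf f(1)$ and $\mathsf f(\phi^2)$ are both $O(\rho^2)$. When $t\le-\rho$, we have $\mathsf f'\le-c|t|$ at these two points, and so between them. Together with \eqref{eq:step1}, this gives
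\begin{equation}\label{eq:step3}
|\chi-1|\le C\rho^2,\qquad |\phi-1|\le C\rho^2/\Lambda\qquad\text{on }[t_1,0].
\end{equation}
So (ii) and (iii) hold on $[t_1,t_g]$, and we are done if $t_1=-\eta$.

Otherwise put $t_2=\min\{t_1,0\}$ and $\langle t\rangle=|t|+b^{-2/3}$. We claim that on $[t_2,t_1]$
\begin{equation}\label{eq:star}
b^{-2}(D\phi)^2+\langle t\rangle(\phi-1)^2+\langle t\rangle^{-1}(\chi-1)^2\le Cb^{-2}.
\end{equation}
If $t_1=-b^2\rho^4$, this is \eqref{eq:step3}. The remaining possibility is $E(t_1)=E_*$. Then $\Lambda(t_1)\asymp b^{-2/3}$ and $|t_1|\le Cb^{-2/3}$, and \eqref{eq:star} holds at $t_1$ by \eqref{eq:step1}. If $t_1>0$, then Lemma~\ref{lem:test} and \eqref{eq:delta} give $|\delta|\le Cb^{-4/3}$ on $[0,t_1]$ and $\int_0^{t_1}|f|\le Cb^{-2}$. By \eqref{eq:flux}, $v$ is bounded on $[0,t_1]$. Integrating $D\phi$ and then $D\chi$ proves the claim.

\emph{Step 4: the rest of $I$.}
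Let $t\in I$ with $t<t_2$, and write $\psi=\phi-1$. We have $G(t)\le5Lb^{-2}$, and $|G(t_2)|\le Cb^{-2}$ by \eqref{eq:taylor} and \eqref{eq:star}. Lemma~\ref{lem:energy}(ii) therefore gives
\[
\int_t^{t_2}\psi^2\le Cb^{-2}.
\]
By the equation for $\chi$ and Cauchy--Schwarz, $|\chi-1|\le Cb^{-1}\langle t\rangle^{1/2}$. Insert this in \eqref{eq:taylor}, and use $\Lambda_0\asymp|t|$ and $b^{-2/3}\psi^2\le b^{-2}+|\psi|^3$. We obtain
\[
b^{-2}(D\psi)^2+\langle t\rangle\psi^2\le C(b^{-2}+|\psi|^3).
\]
Where $|\psi|\ge b^{-2/3}$, it follows that $\big|D|\psi|^{3/2}\big|\le Cb\psi^2$, which has integral at most $Cb^{-1}$. Hence $|\psi|\le Cb^{-2/3}$, and \eqref{eq:star} holds at $t$.

Finally, \eqref{eq:star} shows that $v$ is bounded and that $w-w_0$ and $\Lambda-\Lambda_0$ are $O(b^{-2/3})=o(\lambda)$. In particular $\beta=v_0+o(1)$ for $t\le-\lambda/2$. This proves (ii) and (iii).
\end{proof}

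We can now define the phase of the oscillation. Let $\mathcal S'=\{\vartheta\in\mathcal S:\Gamma(-\eta)\ge5L\}$. Fix a smooth $\zeta_0:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $\vartheta\in\mathcal S'$ let
\[
t_*=-\int_{-\lambda}^0\zeta_0(\Gamma/L-2)\,dt,\qquad
\varsigma(t)=\begin{cases}\zeta_0(2+2t/\lambda)\,\zeta_0(\Gamma/L-4),&-\eta\le t\le0,\\0,&t<-\eta .\end{cases}
\]
Thus $t_*\in I$ is a smoothed version of the time at which $\Gamma$ passes $2L$, restricted to $[-\lambda,0]$. Either $t_*=0$ or $\Gamma(t_*)\le3L$. At times $t\le t_*$ with $P\ne0$, define
\[
\tilde v=v-\varsigma V_N(X),\qquad \mathcal Z=\min\{\Lambda,D\tilde v\}+i\tilde v .
\]
A \emph{crossing} is a time $t<t_*$ at which $\mathcal Z$ is real and positive. At a crossing $D\tilde v>0$, so $\mathcal Z$ always crosses the positive axis transversally and counterclockwise. The number $\mathcal N(\vartheta)$ of crossings is therefore lower semicontinuous on $\mathcal S'$.

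\begin{lem}\label{lem:nonzero}
If $\vartheta\in\mathcal S'$, then $|\mathcal Z|\ge\lambda^C$ on $[-\eta,t_*]$.
\end{lem}

\begin{proof}
We first show that $|\mathcal Z|>b^{-2}$ where $\Gamma\ge2L$. If $\varsigma=0$, then also $D\varsigma=0$, and this is Lemma~\ref{lem:energy}(iv). If $\varsigma\neq0$, then Proposition~\ref{prop:sonic} and \eqref{eq:G} give $\Lambda\ge c|t|$ and $|D\Gamma|+|D(\varsigma V_N)|\le C/|t|$. So $|\mathcal Z|\le b^{-2}$ would imply $|v|\le A+2$ and $|f|\le Cb^{-2}/|t|$. Then $b^2|\phi-1||f|\le Cb^{-1}|t|^{-3/2}=o(1)$, and Lemma~\ref{lem:energy}(iii) gives $\Gamma<2L$.

Now let $t\le t_*$ and $\Gamma(t)<2L$. Then $t\le-\lambda$. Let $t'<t$ be the time at which $\Gamma=2L$. On $[t',t]$ we have $\tilde v=y_N$ and $\Lambda\ge c\lambda$, so
\[
c\min\{\lambda,|Y_N|\}\le|\mathcal Z|\le\lambda^{-C}|Y_N| .
\]
On this interval $E\le C\lambda^\nu$, and its $\sigma$-length is at most $C\log(1/\lambda)$. By \eqref{eq:gronwall}, $b^{-2}<|\mathcal Z(t')|\le\lambda^{-C}(|Y_N(t)|+\lambda^{\nu N})$. The claim follows because $\nu N$ is large.
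\end{proof}

\subsection{The interior region}

A \emph{degenerate point} is a time $t\le-\eta$ at which $P\ne0$ and $v=\min\{\Lambda,Dv\}=0$. At such a point $m>0$ and $f\ge0$, and either $f=0$ or $\Lambda=0$. Define
\begin{gather*}
\mathcal L_0=\{\vartheta\in\mathcal S:\Gamma(-\eta)\le5L\},\qquad
\mathcal L_1=\{\vartheta\in\mathcal P: P\text{ has a degenerate point}\},\\
\mathcal L=\mathcal L_0\cup\mathcal L_1,\qquad \mathcal D=\{\vartheta\in\mathcal P:P\text{ has a zero}\}.
\end{gather*}

\begin{prop}\label{prop:interior}
We have $\mathcal L\subset\mathcal S$ and $\mathcal L\cap\mathcal D=\emptyset$. Moreover $\mathcal N>\sqrt b$ on $\mathcal L\cap\mathcal S'$.
\end{prop}

\begin{proof}
We argue by contradiction along sequences with $\lambda_k\to0$, passing to subsequences freely. We say that a sequence \emph{follows the reference solution} if $\mathcal F\to0$ locally uniformly on $(t_f,0)$. By Proposition~\ref{prop:sonic}(ii) and Lemma~\ref{lem:energy}(i), every sequence in $\mathcal L_0$ does.

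\emph{Step 1: limits.}
Suppose that $|P_k|^2$ has a critical point $t_k^0\le-\eta$ at which $m\ge0$, and let $t_k^0\to t^0\in[-\infty,-\eta]$. By Lemma~\ref{lem:trap}, $P_k$ is not trapped to the right of $t_k^0$, and $h\le C(1+z)$ there. By \eqref{eq:delta}, the functions $J_k$ converge to a locally Lipschitz function $J\ge0$ on $[t^0,0]\cap\mathbb R$. We write $\delta(t)$ for its value of $\delta$. Then $\delta(0)=0$ by \eqref{eq:gate}.

Let $t_k\in[t_k^0,t_g]$ converge to a finite $t$, and let $\xi_k$ correspond to $t_k$. The functions $P_k(\xi_k+\cdot)/(|P_k|+|P_k'|)(\xi_k)$ converge in $C^2_{\rm loc}$ to a nonzero solution of
\[
U''=(z-1+h)U,\qquad h=c_*|U|^{2/a},
\]
with constants $z=z(t)$ and $c_*\ge0$. We call $U$ a \emph{local limit} at $t$. It exists on $\mathbb R$ with $h$ bounded. Indeed, if the critical point stays at a finite distance, then $|U|$ is even about it. Where $U\ne0$ we have $|U|''=f|U|$, with $w=\operatorname{Im}(U'/U)\ge0$ and $wh^a=J(t)$.

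If $c_*>0$, then $f\le0$ at the supremum of $h$. Consequently
\begin{equation}\label{eq:limit}
h=J=0\ \text{ if }t\le t_v,\qquad \delta\ge0\ \text{ and }\ h\le H(t,J(t))\ \text{ if }t\ge t_v .
\end{equation}
In particular $DJ\le\Phi$ for $t>t_v$. If $\delta=0$ and $t>t_v$, then $|U|$ is convex and bounded, so it is constant and $w=\omega$. By compactness, $\sup|1-\omega/w|$ is small for every local limit with $\delta$ small and $t$ away from $t_v$. So by \eqref{eq:delta}, at a zero of $\delta$ in $(t_v,0)$ the right derivative of $\delta$ is $q(\omega)$. Hence
\begin{equation}\label{eq:positive}
\delta(t)>0\qquad\text{if }t\ge t^0\text{ and }t_-<t<0 .
\end{equation}
Also $\delta\le C\eta$ on $[-\eta,0]$. For small $\eta$, all local limits there are thus close to the sonic state, and $\vartheta_k\in\mathcal S$ for large $k$. This proves $\mathcal L\subset\mathcal S$.

\emph{Step 2: the three types of local limit.}
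For $t>t_v$, one of the following holds:
\begin{enumerate}[(a)]
\item $|U|$ is constant and $h=H$;
\item $|U|$ is constant and $\Lambda>0$;
\item $|U|^2$ has a nondegenerate minimum, at which $U=0$ or $\Lambda>0$.
\end{enumerate}
To see this, let $|U|$ be nonconstant and without zeros. If $w\equiv0$, then $|U|$ is concave by \eqref{eq:limit}, which is impossible. So $w>0$ and $\inf|U|>0$. We have $f\ge0$ at the infimum and $f\le0$ at the supremum, so $\Lambda>0$ at the infimum. A root of $f$ with $\Lambda>0$ is a center of the conservative equation for $|U|$, and a nonconstant solution cannot approach it. Hence $f>0$ at the infimum, which is then attained. This is (c).

If (b) occurs at some $t<0$, then the sequence follows the reference solution. Indeed, apply Lemma~\ref{lem:energy}(i) to the Euler solutions with $h_0=h$ and $w_0^2=w^2-f$ at $t_k$. It shows that $J$ agrees with a supersonic Euler solution from $t$ until $\delta$ vanishes. By Lemma~\ref{lem:euler}(i), \eqref{eq:positive} and $\delta(0)=0$, this happens exactly at time $0$. By Lemma~\ref{lem:euler}(iii), that Euler solution is the reference solution.

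Note also that (b) occurs at any limit $t>t_v$ of degenerate points with $\delta(t)>0$. For $\Lambda=0$ would give $f=-\delta<0$, so $v=f=0$ at these points, and the local limit is the supersonic equilibrium.

\emph{Step 3: $\mathcal L\cap\mathcal D=\emptyset$.}
Let $\vartheta_k\in\mathcal L$, and let $t_k^0$ be a zero of $P_k$. Then $J$ vanishes at $\max\{t^0,t_v\}$, so $J\le J^+$ wherever both are defined. With \eqref{eq:positive}, this gives $\delta>0$ at all $t\in(t_v,0)$ with $t\ge t^0$. Since the reference solution has $\delta(t_f)=0$, no subsequence follows it. So $P_k$ has a degenerate point, at $\xi=\xi_e$ say. It lies to the right of the zero, because $m$ increases. By \eqref{eq:flux}, $|P_k|'>0$ to the right of the zero as long as $\xi\le b$, so $\xi_e>b$. By Step~2, $\xi_e/b\to1$. Then \eqref{eq:limit} gives $h\to0$ at $\xi_e$, and hence $w\to0$ there.

Write $r=|P_k|^2$ and $r_e=r(\xi_e)$. We have $r>r_e$ just to the left of $\xi_e$: either $Dv>0$ at $\xi_e$, or $Dv=0$ and $D^2v<0$ by \eqref{eq:v}. Since $P_k$ has a zero, there is a largest $\xi'<\xi_e$ with $r(\xi')=r_e$. From
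\[
\xi_e^nr_ew(\xi_e)=m(\xi_e)\ge\frac sn\,r_e(\xi_e^n-\xi'^n)
\]
we get $\xi'/\xi_e\to1$. So $z-1$, $h$ and $m/(\xi^nr_e)$ tend to $0$ uniformly on $[\xi',\xi_e]$. By \eqref{eq:flux},
\[
\big((\xi^n|P|')^2\big)'=W(\xi,r)\,r',\qquad W(\xi,r)=\frac{m(\xi)^2}{r^2}+\xi^{2n-1}(r^{1/a}+b-\xi).
\]
Integrating over $[\xi',\xi_e]$, and using $(m^2)'=2sm\xi^{n-1}r$, we find
\begin{align*}
(\xi^n|P|')^2\Big|_{\xi'}&=\int_{\xi'}^{\xi_e}\!\int_{r_e}^{r(\xi)}\partial_\xi W(\xi,\tilde r)\,d\tilde r\,d\xi\\
&=\int_{\xi'}^{\xi_e}\xi^{2n-1}(r-r_e)\Big(\frac{2sm}{\xi^nr_e}-1+O(h+|z-1|)\Big)d\xi<0,
\end{align*}
which is absurd.

\emph{Step 4: the number of crossings.}
Let $\vartheta_k\in\mathcal L\cap\mathcal S'$ with $\mathcal N\le\sqrt b$. A $t$-interval of fixed length has $\xi$-length comparable to $b$. So any bounded set of times with measure bounded below contains points $t_k$ whose $\xi$-distance to all crossings tends to infinity.

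Suppose first that the sequence follows the reference solution, and take such $t_k$ in $[-\frac74\eta,-\frac54\eta]$. On $[-2\eta,-\eta]$ we have $\Gamma\ge5L$, hence $\mathcal F\ge cb^{-2}$. By \eqref{eq:rel}, the pair $(\phi-1,\chi-1)/\mathcal F(t_k)^{1/2}$, as a function of $\xi-\xi_k$, converges in $C^1_{\rm loc}$ to a nonzero pair $(\psi,\pi)$. Here $\pi$ is constant and $\psi''+\Lambda_0\psi=2w_0^2\pi$. Moreover, at $t_k$,
\[
0\le\lim\frac{w_0^2G}{\mathcal F}=\psi'^2+\Lambda_0\psi^2-4w_0^2\pi\psi=\max\psi'^2-\frac{4w_0^4\pi^2}{\Lambda_0}.
\]
So $\psi$ is not constant. Within a bounded distance of $\xi_k$, the function $D\phi=(v-v_0)\phi$ therefore passes from below $-c\sqrt L$ to above $c\sqrt L$, with $c$ independent of $L$. Thus $v$ changes sign upward. By Lemma~\ref{lem:energy}(iv) this gives a crossing, a contradiction.

Suppose next that no subsequence follows the reference solution. Then $\vartheta_k\in\mathcal L_1$, and we take a degenerate point as $t_k^0$. Put $t'=\max\{t^0,t_v\}$. Type (b) does not occur. A local limit of type (c) at a time in $(t',0)$ gives a crossing at bounded distance. Indeed, $\tilde v$ changes sign upward near the minimum, at a point where $\Lambda>0$; if $U=0$ at the minimum, then $w\to+\infty$ at that point. This zero of $\tilde v$ is simple, by Lemma~\ref{lem:nonzero} if it lies in $[-\eta,0)$, and by nondegeneracy otherwise.

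So only type (a) occurs far from the crossings, and $h\to H(t,J(t))$ in measure on $(t',0)$. Hence $DJ=\Phi$ there. If $t'\le t_c$, then $J(t')<J^-(t')$, since otherwise $J(t_c)\ge J^-(t_c)$, contrary to \eqref{eq:positive}. If $t'>t_c$, then \eqref{eq:positive} applies at $t'$. In both cases $t'=t^0>t_v$ and $\delta(t^0)>0$. By Step~2, type (b) then occurs at $t^0$, a contradiction.
\end{proof}

\subsection{The winding number}

We regard $Z(\vartheta)=\mathcal Z(t_*)$ as a function of $(\kappa,\log\lambda)$ on $\mathcal S'$. It is continuous, and $|Z|\ge\lambda^C$ by Lemma~\ref{lem:nonzero}. We show that it cannot wind quickly.

\begin{lem}\label{lem:smooth}
There are real functions $Z_1,Z_2,Z_3$ of $(\kappa,\log\lambda)$, smooth on the ball of radius $\lambda^{C\nu}$ about each point of $\mathcal S'$, such that $|\nabla^jZ_i|\le C_{j,N}\lambda^{-C-C\nu j}$ there, and
\[
|Z-\min\{Z_1,Z_2\}-iZ_3|\le\lambda^{\nu N-C}\qquad\text{on }\mathcal S' .
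\]
\end{lem}

\begin{proof}
Use the variables $x=b^{2/3}t$, $\psi=b^{2/3}\log\phi$ and $\pi=b^{4/3}\log\chi$, with primes for $d/dx$. Then $\psi'=v-v_0$ and
\begin{equation}\label{eq:local}
\psi''=b^{4/3}z^{-2}f-b^{-2/3}\big(Dv_0+v^2+(n-1)v\big),\qquad \pi'=b^{2/3}\gamma(\phi^2/\chi-1).
\end{equation}
Fix $\vartheta\in\mathcal S'$ and restrict to $I\cap\{t\ge-2\lambda\}$. By Proposition~\ref{prop:sonic}(ii), $t$ and $\phi-1$ are $O(\lambda)$ there. Also $\chi-1=O(\lambda^2)$, by integration from $t_g$. So $x,\psi,\pi=O(\lambda^{-\nu})$ and $\psi'=O(1)$. Now $f$ is a smooth function of $(t,\log\phi,\log\chi)$ of size $O(t^2+\log^2\phi+|\log\chi|)$. Hence the derivatives of order $j$ of the right sides of \eqref{eq:local}, in $(x,\psi,\psi',\pi,\log b)$, are at most $C_j\lambda^{-C\nu}$ near the solution. The same holds for $\Gamma$, for $b^{2/3}\Lambda$, and for $X$ when $t\le-\lambda/2$.

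The linearization of \eqref{eq:local} is
\[
\hat\psi''=-M\hat\psi+k\hat\pi+O(b^{-2/3})\hat\psi',\qquad \hat\pi'=O(1)\hat\psi+O(b^{-2/3})\hat\pi,
\]
with $M=b^{2/3}z^{-2}\Lambda$ and $k=2w^2z^{-2}$. By Proposition~\ref{prop:sonic}(ii),
\[
c|x|-C\le M\le Cb^{2/3},\qquad |M'|\le C,\qquad |k'|\le Cb^{-2/3}.
\]
Add a fixed compactly supported function of $x$ to $M$, to get $\tilde M\ge c(1+|x|)$. Then
\[
\mathcal E=\hat\psi'^2+\tilde M(\hat\psi-k\hat\pi/\tilde M)^2+\hat\pi^2/\tilde M\qquad\text{satisfies}\qquad |\mathcal E'|\le\frac{C\mathcal E}{1+|x|}.
\]
So the linearized flow between any two times has norm at most $\lambda^{-C\nu}$.

By the data of a solution we mean the initial value of $(x,\psi,\psi',\pi,\log b)$. By variation of constants, solutions whose data are within $\lambda^{C\nu}$ of the given data exist on the same interval and stay close to the given solution. By induction on $j$, their derivatives of order $j\ge1$ in the data and in $x$ are at most $C_j\lambda^{-C\nu j}$. For these solutions define $t_*$ by the same formula, with the integrand set to zero once $\Gamma$ has reached $3L$. Since $D\Gamma<0$ where $\Gamma\ge L$, the time $t_*$ is a smooth function of the data and of $\log\lambda$. So are the values of $\Lambda$, $D\tilde v$ and $\tilde v$ at $t_*$, in which the second factor of $\varsigma$ may be omitted. Their derivatives of order $j$ are at most $C_{j,N}\lambda^{-C-C\nu j}$.

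Let $Z_1,Z_2,Z_3$ be these three values for the solution with initial state $(X,Y_N)=(X_\vartheta,0)$. At this state $t/\lambda$, $(\log\phi)/\lambda$, $(\log\chi)/\lambda^2$ and $v$ are smooth functions of $(\kappa,\lambda,E)$, up to $\lambda=E=0$. Also $b^2=z^2\lambda^{-3-\nu}$. So the derivatives of its data in $(\kappa,\log\lambda)$ are $O_{j,N}(\lambda^{-\nu})$. By \eqref{eq:gate}, these data are within $\lambda^{\nu N-C}$ of the true ones. The lemma follows.
\end{proof}

\begin{prop}\label{prop:winding}
Let $\mathcal C\subset\mathcal S'$ be a simple arc from $\lambda=\lambda_0$ to $\lambda=\lambda_1$. Suppose that, apart from its endpoints, it lies in the interior of $[-A,\kappa_1]\times[\lambda_1,\lambda_0]$. If $\lambda_1$ is small, the increment of $\arg Z$ along $\mathcal C$ is at most $\lambda_1^{-C\nu}$ in absolute value.
\end{prop}

\begin{proof}
Map the rectangle in $(\kappa,\log\lambda)$ affinely onto the unit square. Multiply each $Z_i$ by a cutoff that equals $1$ on $\mathcal C$ and is supported in the balls of Lemma~\ref{lem:smooth}. We get functions on the square with $C^j$ norms at most $C_{j,N}\lambda_1^{-C-C'\nu j}$, where $C'$ is independent of $j$, $\nu$ and $N$.

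By Jackson's theorem \cite[Chapter~6]{Lorentz}, a function $\varphi\in C^j([0,1]^2)$ is uniformly within $C_jM^{-j}\|\varphi\|_{C^j}$ of a polynomial of degree at most $M$. Take $M=\lceil\lambda_1^{-(C'+1)\nu}\rceil$ and fix $j$ with $\nu j$ large. We obtain real polynomials $p_1,p_2,p_3$ of degree at most $M$ such that $\hat Z=\min\{p_1,p_2\}+ip_3$ satisfies $|\hat Z-Z|<|Z|$ on $\mathcal C$. So the increments of $\arg\hat Z$ and $\arg Z$ differ by less than half a turn.

By Sard's theorem, we may add small constants to the $p_i$ so that the zeros of $(p_1,p_3)$ and of $(p_2,p_3)$ are nondegenerate, distinct from each other and off the boundary. We may also assume that $p_3$ vanishes identically on no side. By B\'ezout's theorem, $\hat Z$ then has at most $2M^2$ zeros, each of index $\pm1$. Close $\mathcal C$ to a Jordan curve along the boundary of the square. The winding number of $\hat Z$ on this curve is the sum of the indices inside it. On the boundary $p_3$ has at most $4M$ zeros, so the added part contributes $O(M)$. The increment along $\mathcal C$ is therefore $O(M^2)$.
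\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Suppose that every solution of the family is trapped somewhere. Trapping is an open condition and persists to the left, where it excludes zeros and degenerate points. So these points lie in a compact interval, locally uniformly in $\vartheta$. In particular $\mathcal D$ is closed. Degenerate points cannot converge to a zero of the limiting solution, since then $w=|P'/P|\to\infty$ and both $f$ and $\Lambda$ would be positive. So $\mathcal L_1$ is closed. The set $\mathcal L_0$ is closed by Proposition~\ref{prop:sonic}(ii).

By Proposition~\ref{prop:interior}, the closed set $\mathcal L$ is contained in the relatively open set
\[
\mathcal V=\mathcal S\setminus\big(\mathcal D\cup\{\vartheta\in\mathcal S':\mathcal N\le\sqrt b\}\big).
\]
Choose a smooth function on $\mathcal P$ that equals $0$ on $\mathcal L$ and $1$ outside $\mathcal V$. By Proposition~\ref{prop:sonic}(i), it is $1$ on the side $\kappa=-A$ and $0$ on the side $\kappa=\kappa_1$. Take a value in $(0,1)$ that is regular for this function and for its restriction to $\lambda=\lambda_0$. The level set is a properly embedded curve with an odd number of endpoints, all on $\lambda=\lambda_0$. One of its components is therefore a simple arc $\mathcal C$ that starts on $\lambda=\lambda_0$ and along which $\lambda\to0$. It lies in $\mathcal V\setminus\mathcal L\subset\mathcal S'$.

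For $\vartheta\in\mathcal C$, the solution has no zero and no degenerate point. With Lemma~\ref{lem:nonzero}, this shows that $\mathcal Z$ is continuous and nonzero for all $t\le t_*$ in the interval of existence. At trapped times below $-\eta$ we have $\operatorname{Im}\mathcal Z<0$. Take the principal value of $\arg\mathcal Z$ there and continue it up to $t_*$. This defines an argument $\Theta(\vartheta)$ of $Z(\vartheta)$ that is continuous along $\mathcal C$. Since every crossing is counterclockwise,
\[
\Theta\ge2\pi(\mathcal N-1)\ge2\pi(\sqrt b-1)\ge c\lambda^{-3/4}.
\]
Now stop $\mathcal C$ when it first reaches $\lambda=\lambda_1$. By Proposition~\ref{prop:winding}, $\Theta$ exceeds its initial value there by at most $\lambda_1^{-C\nu}$. If $C\nu<3/4$, we get a contradiction as $\lambda_1\to0$.

So some solution of the family is never trapped. By Lemma~\ref{lem:trap} and Proposition~\ref{prop:exterior}, it gives the required profile. Since $\lambda_0$ can be taken arbitrarily small, $b=-2\Omega$ can be arbitrarily large.
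\end{proof}

\section{Self-similar blow-up}\label{sec:blowup}

Fix $Q$ and $\Omega$ from Theorem~\ref{thm:profile}. The letter $t$ again denotes the time in \eqref{eq:nls}, and we take $T=1$.

\subsection{Functional setting}

Let $M=p\|Q\|_\infty^{p-1}$. Fix $s_1\in(s_c,d/2)$ and an integer $k>d/2+2M$. Let $\mathcal X$ be the completion of the radial functions in $C_c^\infty(\mathbb R^d;\mathbb C)$ under
\[
\|u\|^2=\|u\|_{\dot H^{s_1}}^2+\|\nabla^ku\|_{L^2}^2,
\]
regarded as a real Hilbert space. By Cauchy--Schwarz, $\|\hat u\|_{L^1}\le C\|u\|$. Hence $\mathcal X\subset L^\infty$, and Young's convolution inequality makes $\mathcal X$ an algebra. By \eqref{eq:symbol} and scaling, the part of $Q$ at $|y|\sim2^j$ in a smooth dyadic decomposition has norm $O(2^{-j(s_1-s_c)})$. So $Q\in\mathcal X$.

The group $e^{it\Delta}$ is unitary on $\mathcal X$, and the nonlinearity is a polynomial in $u$ and $\overline u$. By the contraction principle, \eqref{eq:nls} is locally well posed in $\mathcal X$, with smooth dependence on the data. Write
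\[
u(t,x)=(1-t)^{-a/2}e^{-i\Omega\tau}V\big(\tau,x/\sqrt{1-t}\big),\qquad \tau=-\log(1-t).
\]
The choice $V\equiv Q$ gives a solution in $C([0,1);\mathcal X)$. Hence the map $\mathcal R:V(0)\mapsto V(1)$ is defined and smooth near $Q$, and it fixes $Q$. Explicitly,
\[
\mathcal R(u(0))=e^{-a/2+i\Omega}\,u(t_1,e^{-1/2}\,\cdot),\qquad t_1=1-e^{-1}.
\]
By the scaling and phase symmetries, $V(j+1)=\mathcal R(V(j))$.

\subsection{Spectral theory for the linearized map}

Let $S$ be the derivative of $\mathcal R$ at $Q$, and put $\mu_0=(s_1-s_c)/2$.

\begin{lem}\label{lem:essential}
The essential spectral radius of $S$ is at most $e^{-\mu_0}$.
\end{lem}

\begin{proof}
For $W\in\mathcal X$, consider the maps $v\mapsto Wv$ from $\mathcal X$ to $\dot H^{s_1}$, and $v\mapsto\nabla^k(Wv)-W\nabla^kv$ from $\mathcal X$ to $L^2$. Both have norm at most $C\|W\|$. By Rellich's theorem they are compact when $W\in C_c^\infty$. By density they are compact for every $W\in\mathcal X$.

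The linearized equation is $i\partial_tv+\Delta v=W_1v+W_2\overline v$, where $W_1,W_2\in C([0,t_1];\mathcal X)$ and $|W_1|+|W_2|\le M/(1-t)$. Let $v_j$ be solutions with $v_j(0)\rightharpoonup0$. Then $v_j(t)\rightharpoonup0$ for every $t$. Duhamel's formula, dominated convergence and Gronwall's inequality give
\[
\|v_j(t_1)\|_{\dot H^{s_1}}\le\|v_j(0)\|_{\dot H^{s_1}}+o(1),\qquad \|\nabla^kv_j(t_1)\|_{L^2}\le e^M\|\nabla^kv_j(0)\|_{L^2}+o(1).
\]
The rescaling in $\mathcal R$ multiplies the $\dot H^r$ norm by $e^{-(r-s_c)/2}$. By the choice of $k$,
\[
\|Sv_j(0)\|\le e^{-\mu_0}\|v_j(0)\|+o(1).
\]
If $\Pi_j$ projects onto the first $j$ vectors of an orthonormal basis, it follows that $\limsup_j\|S-S\Pi_j\|\le e^{-\mu_0}$.
\end{proof}

Outside the disc of radius $e^{-\mu_0}$, the spectrum of the complexification of $S$ thus consists of isolated eigenvalues of finite multiplicity. Choose $\mu\in(0,\mu_0)$ so that none has modulus $e^{-\mu}$. The Riesz projections for this circle are real. They give an invariant splitting $\mathcal X=\mathcal X_{\rm st}\oplus\mathcal X_{\rm un}$ with $\dim\mathcal X_{\rm un}<\infty$. The spectrum lies strictly inside the circle on $\mathcal X_{\rm st}$, and strictly outside it on $\mathcal X_{\rm un}$.

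\subsection{Stability and localization}

\begin{prop}\label{prop:data}
There are radial $u_0\in C_c^\infty$ for which $\sup_{j\ge0}e^{\mu j}\|\mathcal R^j(u_0)-Q\|$ is arbitrarily small.
\end{prop}

\begin{proof}
By density, $\mathcal X_{\rm st}$ has a complement $\mathcal X_0$ that consists of radial $C_c^\infty$ functions. Let $\mathcal Y$ be the space of sequences $(v_j)_{j\ge0}$ in $\mathcal X$ with finite norm $\sup_je^{\mu j}\|v_j\|$. Let $\mathcal Y_0$ be the subspace on which $v_0\in\mathcal X_0$. The map
\[
\mathcal G\big((v_j)_j\big)=\big(Q+v_{j+1}-\mathcal R(Q+v_j)\big)_j
\]
is $C^1$ from a neighborhood of $0$ in $\mathcal Y$ to $\mathcal Y$. It vanishes at $0$, and its derivative there is $(v_j)_j\mapsto(v_{j+1}-Sv_j)_j$.

This derivative is an isomorphism from $\mathcal Y_0$ onto $\mathcal Y$. Indeed, consider $v_{j+1}-Sv_j=g_j$ with $(g_j)_j\in\mathcal Y$. The unstable components of a solution in $\mathcal Y$ must be $v_j^{\rm un}=-\sum_{i\ge j}S^{j-i-1}g_i^{\rm un}$. The value $v_0^{\rm un}$ determines $v_0\in\mathcal X_0$. The stable components are then given by forward iteration, and the resulting sequence lies in $\mathcal Y$.

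By the implicit function theorem, for every small $g\in\mathcal X$ the map $\mathcal G$ has a zero of norm $O(\|g\|)$ with $v_0\in g+\mathcal X_0$. Choose $g$ with $Q+g\in C_c^\infty$, and put $u_0=Q+v_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $u_0$ from Proposition~\ref{prop:data}. The solution exists on $[0,1)$. Lipschitz dependence on the data, on each interval $j\le\tau\le j+1$, gives
\[
\|V(\tau)-Q\|_{L^\infty}\le C\|V(\tau)-Q\|\le Ce^{-\mu\tau}=C(1-t)^\mu .
\]
This is the asserted convergence. It implies the formula for $\|u(t)\|_{L^\infty}$, and since $Q\not\equiv0$ the solution blows up at $T=1$.

For $m\ge k$, the local $H^m$ solution coincides with $u$ by uniqueness in $\mathcal X$. The Moser estimate $\||u|^{p-1}u\|_{H^m}\le C_m\|u\|_\infty^{p-1}\|u\|_{H^m}$ and Gronwall's inequality continue it to all of $[0,1)$. So $u\in C([0,1);H^m)$ for every $m\ge0$.

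Finally, $Q\notin L^{d/a}$ by the lower bound in \eqref{eq:symbol}. Sobolev embedding, scaling and Fatou's lemma give
\[
\|u(t)\|_{\dot H^{s_c}}\ge c\|u(t)\|_{L^{d/a}}=c\|V(\tau)\|_{L^{d/a}}\longrightarrow\infty .\qedhere
\]
\end{proof}

\end{document}
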